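\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\nn}[1]{[\![\,#1\,]\!]}

\title{Sparse Shocks and Global Gas Flows with Large Entropy Variations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the full one-dimensional Euler equations near a gas at rest whose entropy is far from constant. We prove that every such state with entropy of bounded variation is stable for all time, whatever the size of the variation and of the jumps. Perturbations that are small in $BV$ and in acoustic energy give global entropy solutions with uniform local $BV$ bounds. Smallness of the variation is needed only on short intervals, so the total variations of pressure, velocity and entropy may all be arbitrarily large. To our knowledge, earlier results either stop at a finite time or restrict the size or shape of the entropy profile.

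One estimate in the proof parallels, for shock waves, the principle behind the compressive wave computation of Demanet and Peyr\'e: a wavefield stays sparse in a medium of small variation. We split the gradient of the sound field into a part of bounded density and a sparse part, measured in $\ell^3$. Only the sparse part can roughen the entropy, and its cube, summed over all time, is controlled by the energy dissipated in shocks.
\end{abstract}

\section{Introduction}

The motion of an inviscid gas in one dimension is governed, in Lagrangian coordinates, by
\begin{equation}\label{euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad (e+u^2/2)_t+(pu)_x=0,\qquad x\in\R .
\end{equation}
The internal energy $e(v,s)$ is a smooth function of the specific volume and the entropy, with $e_s>0$, and the pressure $p=-e_v$ satisfies $p_v<0<p_{vv}$. Every polytropic ideal gas qualifies. We use $U=(p,u,s)$ as unknown and write $Z(p,s)=\sqrt{-p_v}$ for the sound speed, so that $Z_p>0$. An \emph{entropy solution} is a bounded weak solution, continuous in time with values in $L^1_{\rm loc}$, such that $s_t\ge0$.

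For any profile $\bar s(x)$, the \emph{quiet state} $(\bar p,0,\bar s(x))$ is a stationary solution. Linearizing about it gives
\begin{equation}\label{linear}
Z(\bar p,\bar s(x))^{-2}P_{tt}-P_{xx}=0 .
\end{equation}
If $\bar s$ has small total variation, small perturbations exist for all time by Glimm's theorem \cite{G}. Our question is what happens when $\bar s$ is large.

There are two difficulties. Repeated reflections can amplify the variation of the sound field, already in (\ref{linear}). Moreover, shocks produce entropy, so they alter the medium that reflects them. Temple and Young \cite{TY} controlled these effects up to an arbitrary finite time, for data of large variation whose amplitude is small depending on that time. We control them for all time, and for entropy of any amplitude, when the sound field has small energy.

\subsection{The Sparsity Strategy}

Demanet and Peyr\'e \cite{DP} compute solutions of (\ref{linear}) from a few eigenfunctions by exploiting the sparsity of the wavefield. To show that sparsity persists, they split the wave into pulses and follow the tree of reflections and transmissions without cancellations. Each generation of reflections costs a factor $\Var(\log Z)$, and a geometric series gives an $L^1$ bound when this factor is less than one.

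We do not use their sampling algorithm, but like them we bound reflections by the variation of the medium. An argument of this kind cannot be applied to the whole wavefield, because our medium is too rough. It can be applied to the sparse part of the wavefield, which remembers only a short stretch of the medium. For a finite real sequence $y$, and a finite positive measure $\mu$ on a line, define
\begin{equation}\label{defN}
\|y_i\|=\Big(\sum_i (y_i)_+^3\Big)^{1/3},\qquad
N_\lambda(\mu)=\sup\big\|\mu(I_i)-\lambda|I_i|\big\| .
\end{equation}
The supremum is over finite families of disjoint bounded intervals, single points included. Thus $N_\lambda$ ignores mass of density at most $\lambda$ and takes the $\ell^3$ norm of the remaining clusters. We apply it to $\mu=|Dp|+|Du|$, where $D$ is the derivative in $x$.

\subsection{Main Result}

Fix a pressure $\bar p$ and a compact interval $\mathcal S$, of any length, such that $\{\bar p\}\times\mathcal S$ lies in the interior of the state space.

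\begin{theorem}\label{main}
There are $\eps_0,C_0>0$, depending only on $\bar p$, $\mathcal S$ and the equation of state, with the following property. Let $0<\eps\le\eps_0$ and $d>0$, and let $X\subset\R$ be a set whose points are at least $d/\eps$ apart. Suppose that $s_0$ takes values in $\mathcal S$, that
\begin{equation}\label{hyp1}
|Dp_0|(B)+|Du_0|(B)+|Ds_0|(B\setminus X)\le\eps
\end{equation}
for every interval $B$ of length $d$, and that
\begin{equation}\label{hyp2}
\int_\R (p_0-\bar p)^2+u_0^2\;dx\le\eps^2d .
\end{equation}
Then (\ref{euler}) has an entropy solution with data $U_0=(p_0,u_0,s_0)$ for all $t\ge0$. At every time, and for every such $B$,
\begin{equation}\label{concl}
|Dp|(B)+|Du|(B)+|Ds|(B\setminus X)\le C_0\eps,\qquad
|p-\bar p|+|u|+|s-s_0|\le C_0\eps .
\end{equation}
\end{theorem}

We call the points of $X$ \emph{interfaces}. The jumps of $s_0$ there need not be small. Since $d$ is arbitrary, every profile of bounded variation is covered.

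\begin{corollary}\label{cor}
Let $\bar U=(\bar p,0,\bar s)$, where $\bar s:\R\to\mathcal S$ has finite total variation. For every $\eps'>0$ there is $\eps_1>0$ such that all data with
\[
\|U_0-\bar U\|_{L^\infty}+\Var(U_0-\bar U)+\|(p_0-\bar p,u_0)\|_{L^2}\le\eps_1
\]
have a global entropy solution with $|U-\bar U|\le\eps'$. Its variation on unit intervals is bounded uniformly in space and time.
\end{corollary}

\begin{proof}
Enlarge $\mathcal S$ slightly and take $\eps\le\min(\eps_0,\eps'/(2C_0))$. Let $X$ be the finite set of jumps of $\bar s$ larger than $\eps/4$. For $d$ small, its points are at least $d/\eps$ apart and $|D\bar s|(B\setminus X)\le\eps/2$ whenever $|B|=d$. Theorem \ref{main} then applies for $\eps_1$ small.
\end{proof}

\subsection{Why It Works}

Take $d=1$, and first suppose that there are no interfaces. Three estimates support one another.
\begin{itemize}
\item \emph{Sparsity} (Section \ref{s:sparse}). In unit time, reflections create a sparse part that is a small multiple of the one already present. The variation of the entropy grows by at most the cube of the sparse part.
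\item \emph{Decay} (Section \ref{s:decay}). Sound with variation $\delta$ per unit length is regenerated by reflection at rate $\eps\delta$, and damped by the nonlinearity at rate $\delta^2$. So $\delta$ stays of order $\eps$ as long as the medium does not roughen.
\item \emph{Dissipation} (Section \ref{s:diss}). A concentrated rarefaction must come from a recent reflection, since otherwise it would have spread. A concentrated compression forms a shock, unless reflections cancel it. By the first estimate both exceptions can be absorbed. The sparse part is then controlled by the total dissipation, which is $O(\eps^2)$.
\end{itemize}
At an interface the reflections are not small, and we use their sign. The reflection coefficients on the two sides are opposite. For one of the two families, therefore, reflection does not turn compressions into rarefactions, and the estimates can be closed one family after the other.

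\subsection{Significance}

With $X$ empty, Theorem \ref{main} applies to data of arbitrarily large variation and small amplitude, as in \cite{TY}, and gives an infinite life span. The additional hypothesis (\ref{hyp2}) follows from small amplitude when $p_0-\bar p$ and $u_0$ are supported in a given bounded set. Corollary \ref{cor} appears to be new even for a general step function $\bar s$ with finitely many jumps.

The entropy may also have infinite total variation. For example, the theorem covers weak localized pulses in any periodic $BV$ medium, a setting explored numerically in \cite{KR}. It does not cover large oscillations of pressure or velocity.

\subsection{Related Work}

The closest result is that of Temple and Young \cite{TY}, who identified the role of a length scale like $d$. They later constructed special time-periodic solutions near generic quiet states \cite{TY2}. Liu \cite{L1} and Temple \cite{T} obtained global solutions when $(\gamma-1)$ times the total variation is small, $\gamma$ being the adiabatic exponent. Schochet \cite{S} gave conditions for local existence with large $BV$ data. Global results near a single strong discontinuity include \cite{Ch,CS}. Amadori and Corli \cite{AC} treated a related model with a frozen medium, under an explicit bound on its variation. For the linear equation, Beli, Ignat and Zuazua \cite{BIZ} showed that a dispersion estimate, akin to the $L^1$ bound of \cite{DP}, fails beyond a sharp threshold for the variation.

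Several of our tools are classical. Front tracking is taken from \cite{B}, and wave tracing goes back to Liu \cite{L2}. Decay through the spreading of characteristics is due to Oleinik for scalar laws and to Glimm and Lax \cite{GL} for systems; see also \cite{BC}. The weight with which we measure this spreading is Lax's integrating factor \cite{Lax}.

\section{The Sparse Point of View: from Pulses to Shocks}

This section constructs approximate solutions and reduces Theorem \ref{main} to the three estimates.

Constants $c,C>0$ depend only on $\bar p$, $\mathcal S$ and the equation of state. By scaling we take $d=1$, and by a change of the unit of time $c\le Z\le 1/2$. The hypotheses imply $|p_0-\bar p|+|u_0|\le C\eps$. Truncation and mollification change $\eps$ by a constant factor and enlarge $\mathcal S$ slightly. We may thus assume that $X$ is finite, that $U_0$ is smooth except for jumps of $s_0$ on $X$, and that $U_0$ is constant near $\pm\infty$. The general case follows from (\ref{concl}) and Helly's theorem.

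We set $\delta=K\eps$, where the large constant $K$ is fixed in Section \ref{s:proof}. The constants $c,C$ do not depend on $K$. We choose $\eps_0$ last, and in particular $K\delta^2\le\eps$ and $\delta\le\eps^{2/3}$.

\subsection{Elements of Front Tracking}

Brackets denote jumps, right minus left. A Riemann problem is solved by a left-going acoustic wave, a stationary contact, and a right-going acoustic wave. The strength of a contact is $\beta=[s]$, and $p,u$ are continuous across it. Contacts outside $X$ are called \emph{weak}.

The strength of an acoustic wave is $\sigma=[u]$. Rarefactions have $\sigma>0$ and follow the curves $ds=0$, $dp=\pm Z\,du$. Shocks have $\sigma<0$, deviate from these curves by $O(|\sigma|^3)$, and satisfy
\begin{equation}\label{weyl}
c|\sigma|^3\le-\dot x\,[s]\le C|\sigma|^3 .
\end{equation}
At an interface $x_*$ put $Z_\pm=Z(\bar p,s_0(x_*\pm))$ and $R=(Z_+-Z_-)/(Z_++Z_-)$.

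\begin{lemma}\label{inter}
Suppose that the states involved are within $C\delta$ of $(\bar p,0,s_0(x))$.
\begin{enumerate}
\item[(a)] When acoustic waves $\sigma,\sigma'$ interact, the total strength of each of the three families changes by $O(|\sigma\sigma'|(|\sigma|+|\sigma'|))$. If they go in opposite directions, the new contact is $O(|\sigma\sigma'|(\sigma^2+\sigma'^2))$.
\item[(b)] When $\sigma$ meets a weak contact $\beta$, the acoustic strengths change by $O(|\sigma\beta|)$ and the contact by $O(|\sigma|^3|\beta|)$.
\item[(c)] At an interface, a right-going wave $\sigma$ is reflected as $R\sigma$ and transmitted as $(1-R)\sigma$, up to $O(\delta|\sigma|)$. For a left-going wave, $R$ is replaced by $-R$.
\end{enumerate}
\end{lemma}

We use the algorithm of \cite[Chapter 7]{B}, and call its interaction points \emph{nodes}. Initial jumps, and interactions of physical fronts whose product of strengths is at least a threshold $\rho_0$, are resolved by the Riemann solution. Rarefactions are cut into fans of small fronts, except that a wave of the same family as an incoming front is never cut. At other interactions the physical strengths are kept, or added within a family, and the mismatch leaves as a non-physical front of speed $1$.

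We add one rule. An acoustic front that hits an interface is always resolved by the Riemann solution, while a non-physical front crosses it unchanged.

Contacts are exactly stationary. Each acoustic front has a speed strictly between the characteristic speeds on its two sides. These speeds are perturbed slightly so that only two fronts enter a node, and no acoustic front is at a node when $t=1$. A time with the latter property is called \emph{regular}.

The data to which we apply the algorithm are step functions such that, for every interval $B$ of length one,
\begin{equation}\label{H}
(|Dp|+|Du|)(B)\le\delta,\quad |Ds|(B\setminus X)\le3\eps,\quad
|p-\bar p|+|u|\le2\delta,\quad |s-s_0|\le5\eps . \tag{H}
\end{equation}
For $B=[j,j+1)$ let $B^+=[j-3,j+4)$. The \emph{truncated problem} is obtained by restricting the data, and $s_0$, to $B^+$ and extending them by constants. It has at most one interface.

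\begin{lemma}\label{ft}
Assume (\ref{H}) and let $0<\eta\le\eps$. For $\rho_0$ small, the truncated problem has a front tracking solution on $0\le t\le1$ with finitely many nodes. Each rarefaction front, each error in a shock speed, and the total non-physical strength are at most $\eta$. The total strength of the fronts other than the interface is at most $C\delta$. Moreover,
\[
\sum_{\text{nodes off }X}|\sigma\sigma'|\le C\delta^2,\qquad
\sum_{\text{acoustic hits on }X}|\sigma|\le C\delta,\qquad
\sum_{x\notin X}\beta^*(x)\le C\eps,
\]
where $\beta^*(x)$ is the largest absolute strength of a contact at $x$. Throughout the strip, $|p-\bar p|+|u|\le C\delta$ and $|s-s_0|\le C\eps$.
\end{lemma}

Both lemmas are variants of standard facts and are proved in the Appendix. No front is faster than $1$. Hence under (\ref{H}) the untruncated problem is also solvable for unit time, and agrees with each truncated one on the domain of determinacy of $B^+$.

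\subsection{Discretization}

Fix an integer $T$ and a small $\eta>0$. Put $\eta_n=\eta^{2^{T-n}}$ for $0\le n\le T$, so that $\eta_{n-1}=\eta_n^2$. The symbol $o(1)$ refers to $\eta\to0$ with $\eps$, $T$ and $U_0$ fixed, and is uniform in everything else.

At time $n$ we \emph{resample} the current state $U(n-)$, starting from $U(0-)=U_0$. Choose points $x_j$, including those of $X$, at most $\eta_n$ apart and at most $C/\eta_n$ per unit length, such that $U(n-)$ oscillates by at most $\eta_n$ on each $(x_j,x_{j+1})$. On that interval let $U^n$ be the value of $U(n-)$ at $x_j+$. If $U^n$ satisfies (\ref{H}), run front tracking with accuracy $\eta_n$ until time $n+1$.

The intervals $(x_{j-1},x_j]$ are called \emph{cells}. For an interval $I$, let $I^\sharp$ be the union of the cells with $x_j\in I$. Resampling is useful because an error $O(\eta_{n-1})$ per cell adds up to $o(1)$. Each jump of $U^n$ is, up to $O(\eta_n)$, either zero or a single front of $U(n-)$. Hence
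\begin{equation}\label{fans}
\text{each rarefaction, and each acoustic wave from $X$, issued at time $n$ is $O(\eta_n)$.}
\end{equation}

We describe the right-going family from now on. A tilde denotes the corresponding object for the left-going family, for which all statements hold symmetrically. Each local argument takes place in an interval shorter than $1/\eps$, so it involves at most one interface. Let $a(x)$ be $1$ to its left and $1/(1-R)$ to its right, or $1$ if there is none. We take $a$, $\tilde a$ and $s_0$ right-continuous. Define
\[
G(U,x)=\frac{a(x)}2\Big(u+\int_{\bar p}^p\frac{dp'}{Z(p',s_0(x))}\Big),\qquad
g(U,x)=\frac1{Z(p,s)}\Big(\frac{Z(p,s_0(x))}{Z(\bar p,s_0(x))}\Big)^{1/2}.
\]
In $\tilde G$ the integral has a minus sign. For a step function $U$, let $z$ be the signed measure with mass $G(U(x+),x)-G(U(x-),x)$ at each jump. Let $W(J)=\int_Jg\,dx$, which is comparable to $|J|$. We write $z_n$ and $\mu_n=|Dp|+|Du|$ for the measures of $U^n$. They have the following properties.
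\begin{itemize}
\item[(Z1)] A right-going wave contributes $a\sigma+O(\eps|\sigma|)$ to $z$, a left-going wave $O(\eps|\sigma|)$, and a contact nothing. Also $Du=z/a+\tilde z/\tilde a$, and $\mu_n$ is comparable to $|z_n|+|\tilde z_n|$.
\item[(Z2)] On intervals of bounded length, $z(J)$ and $W(J)$ are Lipschitz in $U$ for the sup norm. For $z$ this follows from summation by parts.
\item[(Z3)] The mass $z_n(\{x_j\})$ equals the $z$-measure of $(x_{j-1},x_j]$ before resampling, up to errors whose absolute values sum to $o(1)$. Indeed, $G$ is uniformly continuous in $x$ between interfaces, and both quantities are $O(\eta_n)$ when $x_j\in X$.
\end{itemize}

\subsection{Proof of Theorem \ref{main}}\label{s:proof}

We show by induction that $U^n$ satisfies (\ref{H}) for $n\le T$ if $\eta$ is small. This is clear for $n=0$. Assume it for $n<n_0$.

Let $\mathfrak h(p,s)=e+pv$ be the enthalpy, so that $\mathfrak h_p=v$, $\mathfrak h_{pp}=-Z^{-2}$ and $\mathfrak h_s>0$. By Taylor's formula,
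\[
\mathcal E=u^2/2+e+\bar pv-\mathfrak h(\bar p,s)
\]
is comparable to $u^2+(p-\bar p)^2$. The sum of its first three terms is conserved, with flux $(p-\bar p)u$. Thus $\frac{d}{dt}\int\mathcal E=\sum_{\rm shocks}\dot x\,[\mathfrak h(\bar p,s)]+o(1)$. Put $D_n=\int_n^{n+1}\sum_{\rm shocks}|\sigma|^3dt$. By (\ref{weyl}), for $n\le n_0$,
\begin{equation}\label{energy}
\int_\R\big((p^n-\bar p)^2+(u^n)^2+|s^n-s_0|\big)\,dx+\sum_{k<n}D_k\le C\eps^2+o(1).
\end{equation}
In particular, every unit interval contains a point where $|p^n-\bar p|+|u^n|\le C\eps$. We call it a \emph{calm point}.

Section \ref{s:three} proves the following, for a suitable constant $\Lambda>0$.
\begin{itemize}
\item \emph{Sparsity.} For $n<n_0$ and any interval $I\subset B=[j,j+1)$,
\begin{equation}\label{E1}
|Ds((n+1)-)|(I\setminus X)\le|Ds^n|(I\setminus X)+CN_\Lambda(\mu_n|_{B^+})^3+o(1).
\end{equation}
\item \emph{Decay.} For every unit interval $B$,
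\begin{equation}\label{E2}
\mu_{n_0}(B)\le CK^{5/6}\eps+o(1).
\end{equation}
\item \emph{Dissipation.}
\begin{equation}\label{E3}
\bN:=\sup_{|B|=1}\Big(\sum_{n<n_0}N_\Lambda(\mu_n|_B)^3\Big)^{1/3}\le C\eps^{2/3}+o(1).
\end{equation}
\end{itemize}
For $K$ large, (\ref{E2}) gives the first bound in (\ref{H}), and calm points give the third. Resampling satisfies $|Ds^n|(I\setminus X)\le|Ds(n-)|(I^\sharp\setminus X)$, and $\sum\eta_n<1$. Iterating (\ref{E1}) therefore gives
\[
|Ds^{n_0}|(B\setminus X)\le2\eps+C\bN^3+o(1)\le3\eps .
\]
On a unit interval without interfaces, $s^{n_0}-s_0$ now oscillates by at most $4\eps$. The last bound in (\ref{H}) follows from (\ref{energy}), and the induction is complete.

The approximations satisfy (\ref{concl}) on $[0,T]$, and are Lipschitz in time in $L^1_{\rm loc}$ up to errors $o(1)$. They satisfy (\ref{euler}) and $s_t\ge0$ up to errors $o(1)$ in the sense of distributions. Helly's theorem, as $\eta\to0$ and then $T\to\infty$, yields the solution. \qed

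\section{Sparsity, Decay, and Dissipation Estimates}\label{s:three}

The expression $\|\cdot\|$ in (\ref{defN}) is monotone, subadditive and positively homogeneous. Hence
\begin{equation}\label{mink}
N_{\lambda+\lambda'}(\mu+\mu')\le N_\lambda(\mu)+N_{\lambda'}(\mu'),\qquad
N_{\beta\lambda}(\beta\mu)=\beta N_\lambda(\mu)\quad(\beta>0).
\end{equation}
If $\mu,\mu'$ are carried by disjoint intervals, then also $N_\lambda(\mu+\mu')\le N_\lambda(\mu)+N_\lambda(\mu')$.

A small error in each term of a sequence is harmless. If $y_i,y_i'\ge0$ and $\sum y_i\le C$, then
\[
\|y_i-y_i'\|\le\|y_i-y_i'-\varrho\|+\|\min(y_i,\varrho)\|\le\|y_i-y_i'-\varrho\|+C\varrho^{2/3}.
\]
We use this without further comment. We also need a covering lemma.

\begin{lemma}\label{cover}
Let $\rho$ be a positive measure with finite support on a line, let $\Psi$ be a monotone function, and let $I_i$ be disjoint intervals. Let $J_i$ be the open interval between the images of the first and last atoms in $I_i$, possibly empty. Then the $J_i$ are disjoint, $\Psi^{-1}J_i\subset I_i$, and
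\[
\|\rho(I_i)-\rho(\Psi^{-1}J_i)\|\le2\Big(\sum_y\rho(\Psi^{-1}\{y\})^3\Big)^{1/3}.
\]
\end{lemma}

\begin{proof}
The first two claims follow from monotonicity. The remaining mass in $I_i$ lies in the fibers over the two endpoints of $J_i$. For each $y$, we have $\sum_i\rho(I_i\cap\Psi^{-1}\{y\})^3\le\rho(\Psi^{-1}\{y\})^3$.
\end{proof}

\subsection{Analysis of Sparsity}\label{s:sparse}

The waves about to be reflected at an interface $x_*$ as right-going \emph{rarefactions} are measured by
\begin{equation}\label{iota}
\iota_n=\begin{cases}(\tilde z_n)_+\ \text{restricted to }(x_*,x_*+1),&R\le0,\\
|\tilde z_n|\ \text{restricted to }(x_*,x_*+1),&R>0.\end{cases}
\end{equation}

\begin{proposition}\label{step}
There is a constant $\Lambda>0$ such that the following holds. Let $U^n$ satisfy (\ref{H}), and let $n+t_*$ be regular, $0<t_*\le1$. Then (\ref{E1}) holds, and there are a nondecreasing map $\Phi$ and positive measures $\alpha,\alpha',b$ on $\R$ with the properties below. Here $B=[j,j+1)$ and $N=N_\Lambda(\mu_n|_{B^+})$.
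\begin{enumerate}
\item[(i)] Let $J$ be an interval with $|J|\le1$. Let $z^1,W^1$ be the values of $z,W$ on $J$ at time $n+t_*$, and $z^0,W^0$ their values on $\Phi^{-1}J$ for $U^n$. With $r=(\alpha+b)(J)+C\eta_n$ and some $\kappa\in[ct_*,Ct_*]$,
\[
z^1\le z^0+r,\qquad \kappa z^1-Cr-\alpha'(J)\le W^1-W^0\le\kappa z^0+Cr+\alpha'(J).
\]
If $J$ is to the left of the interface, then also $z^1\ge z^0-r$.
\item[(ii)] If $\operatorname{dist}(B,X)>4$, then $\alpha(B)\le C\delta\eps$ and $\alpha'(B)\le C\delta^2$. In any case $\alpha(B)\le C\delta^2$ and $\alpha'(B)\le C\delta$.
\item[(iii)] For disjoint intervals $J_i\subset B$,
\[
N_{C\delta}\big((\alpha+\alpha')|_B\big)\le C\delta N+o(1),\qquad
\big\||\Phi^{-1}J_i|-C|J_i|\big\|\le CN+o(1).
\]
\item[(iv)] The measure $b$ is carried by the intervals $(x_*,x_*+1)$, $x_*\in X$. If $x_*\in B$, the part belonging to $x_*$ has mass at most $C(\iota_n(\R)+\delta^2)$, and satisfies
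\[
N_{C\lambda}(b)\le CN_\lambda(\iota_n)+C\lambda N+o(1),\qquad \delta\le\lambda\le1 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
All objects will be defined locally, so we work with the truncated problem. We shift time so that the step is $[0,t_*]$, and drop the index $n$. There are five steps.

\medskip\noindent\emph{1. Paths and sources.}
From each point we draw a \emph{path}. It follows a right-going acoustic front whenever it is on one, the leftmost if several start at the point. Otherwise it moves with speed $Z(U)$, crossing all other fronts transversally. Paths have speeds in $[c,1/2]$, and two paths that meet stay together. Let $\Phi(x)$ be the position at time $t_*$ of the path from $(x,0)$. The \emph{tube} of $J$ is the set of points whose paths end in $J$.

If right-going fronts enter a node, at most one leaves it. We place there a \emph{source}, whose size is the absolute change in the sum of the weighted strengths $a\sigma$ of these fronts. A right-going front that starts at $t=0$, or at any other node, is \emph{new}. It carries a source of size $|a\sigma|$, placed on it just after its birth.

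Moving the sources along their paths to time $t_*$ gives a measure
\[
m=m_0+m_X+q .
\]
Here $m_0$ comes from $t=0$, $m_X$ from fronts born later at the interface, and $q$ from the rest. Let $b$ be the part of $m_X$ due to rarefactions.

By induction over the nodes, $|a\sigma|$ is at most the sum of the sources whose paths run along the front $\sigma$. The same holds for $(a\sigma)_+$ with the sources on new shocks omitted. A path crosses a vertical line, or a left-going path, at most once. Lemmas \ref{inter} and \ref{ft} therefore give
\begin{equation}\label{mass}
m(\R)\le C\delta,\qquad q(\R)\le C\delta^2,\qquad q(\R)\le C(\delta\eps+\delta^3)\ \text{ if there is no interface.}
\end{equation}
They also show that the left-going fronts and weak contacts met by one path have total strength at most $C\delta$. Summing over the sources,
\begin{equation}\label{cross}
\sum|\sigma\sigma'|\le C\delta\,m(J),
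\end{equation}
where the sum is over crossings, in the tube of $J$, of a right-going $\sigma$ with such a front $\sigma'$.

Let $\cK$ be the sum of $|\sigma|^3|\sigma'|$ over all these crossings, plus the sum of $|\sigma\sigma'|(|\sigma|+|\sigma'|)$ over all mergers of two right-going fronts, plus the same sums for the left-going family. In the tube of a point $y$, every right-going front has $|\sigma|\le Cm(\{y\})$. Two paths merge only once, so its mergers satisfy $\sum|\sigma\sigma'|\le Cm(\{y\})^2$. With (\ref{cross}),
\begin{equation}\label{cubic}
\cK\le C\sum_y\big(m(\{y\})^3+\tilde m(\{y\})^3\big).
\end{equation}

\medskip\noindent\emph{2. The width of a tube.}
Let $J$ be a bounded interval. The points at time $t$ whose paths end to the left of $J$ form a half-line. Call its endpoint $x_-(t)$, and define $x_+(t)$ likewise on the right. These curves bound the tube and have slopes in $[c,1/2]$. Let $w(J)$ and $\underline w(J)$ be the maximum and minimum of $x_+-x_-$.

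For almost every $t$, each curve either avoids the fronts and has speed $Z$, or runs along a right-going rarefaction. It cannot run along a shock, because paths enter a shock from both sides. So $\dot x_\pm=Z+O(\eta)$, and $W(t)=\int_{x_-}^{x_+}g\,dx$ satisfies
\[
W'=\sum\big([gZ]-\dot x[g]\big)+O(\delta)\,|Ds_0|\big((x_-,x_+)\big)+O(\eta).
\]
The sum is over the acoustic fronts between $x_-$ and $x_+$. We used that $gZ$ depends only on $p$ and $s_0(x)$, and equals $1$ when $p=\bar p$. In particular, weak contacts contribute nothing.

A right-going front contributes $gZ_p[p]+O(\sigma^2)=Z_p(\bar p,s_0(x))\sigma+O(\delta|\sigma|)$. A left-going front contributes $(2Zg_p+gZ_p)[p]+O(\sigma^2)$. This is $O(\delta|\sigma|)$, because the coefficient vanishes when $s=s_0(x)$.

Let $\zeta(t)$ be the sum of $a\sigma$ over the right-going fronts in the tube. On each side of the interface, $Z_p(\bar p,s_0)/a$ is a positive constant up to $O(\eps)$. A left-going path or a vertical line stays in the tube for a time at most $Cw(J)$. In particular the tube straddles the interface for at most that long, and meanwhile $W'$ and $\zeta$ are $O(\delta)$. So there is a function $k(t)\in[c,C]$ such that, for $t<t'$,
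\begin{equation}\label{width}
\Big|W(t')-W(t)-\int_t^{t'}k\zeta\Big|\le C\big(\delta m(J)+(\delta^2+\chi\delta)\,w(J)+\eta\big).
\end{equation}
Here $\chi=1$ if the tube meets the interface and $\chi=0$ otherwise. Since $|\zeta|\le m(J)$ and $\delta$ is small,
\begin{equation}\label{crude}
w(J)\le C_1\big(\underline w(J)+m(J)+\eta\big).
\end{equation}

\medskip\noindent\emph{3. A reflection preserves sparsity.}
For a positive measure $\omega$ at time $t_*$, let $\cN_\lambda(\omega)=\sup\|\omega(J_i)-\lambda w(J_i)\|$ over disjoint intervals. It obeys (\ref{mink}). Put
\[
\Theta=\frac1{2C_1},\qquad H=\max\big(\cN_\Theta(m),\tilde\cN_\Theta(\tilde m)\big)\le C\delta .
\]
By (\ref{crude}), disjoint intervals satisfy
\begin{equation}\label{wh}
w(J_i)\le C\big(\underline w(J_i)+h_i+\eta\big),\qquad h_i\ge0,\quad\|h_i\|\le H .
\end{equation}
Consequently, for $\lambda\le C$ and $\omega(\R)\le C$,
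\begin{equation}\label{convert}
\|\omega(J_i)-C\lambda\,\underline w(J_i)\|\le\cN_\lambda(\omega)+C\lambda H+o(1).
\end{equation}
Since $\underline w(J)\le|J|$, the right side bounds $N_{C\lambda}(\omega)$, and hence the $\ell^3$ norm of the atoms of $\omega$. With (\ref{cubic}) this gives
\begin{equation}\label{KH}
\cK+\sum_y\big(m(\{y\})^3+\tilde m(\{y\})^3\big)\le CH^3+o(1).
\end{equation}

Now fix $x$, and let $\Psi(t)$ be the endpoint of the left-going path from $(x,t)$. Let $\rho$ be a finitely supported measure in $t$ whose image under $\Psi$ is at most $\omega$. Consider some new right-going fronts born at $x$, whose sources at each time $t$ add up to at most $\beta\rho(\{t\})$. Let $m_x$ be their contribution to $m$. We claim that
\begin{equation}\label{reflect}
\cN_{C\beta\lambda}(m_x)\le C\beta\big(\tilde\cN_\lambda(\omega)+\lambda H+o(1)\big).
\end{equation}

First apply Lemma \ref{cover} to disjoint time intervals $I_i$. The left-going tube of $J_i$ lies between two paths that leave $x$ during $I_i$, so its minimal width is at most $|I_i|$. Apply (\ref{convert}) to the $J_i$ and to single points. This gives
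\[
N_{C\lambda}(\rho)\le C\big(\tilde\cN_\lambda(\omega)+\lambda H\big)+o(1).
\]
Next take any disjoint intervals $J_i$ at time $t_*$. Let $I_i$ be the closed interval spanned by the birth times of the chosen fronts in the right-going tube of $J_i$. Paths move at speed at least $c$, so $|I_i|\le Cw(J_i)$. Paths are ordered, so the $I_i$ overlap only at endpoints.

Thus $m_x(J_i)$ is at most $\beta$ times the $\rho$-measure of the interior of $I_i$, plus shares of the sources at its two endpoints. The shares at any one time $t$ sum to at most $\beta\rho(\{t\})$. Hence $\|m_x(J_i)-C\beta\lambda w(J_i)\|\le3\beta N_{C\lambda}(\rho)$, and (\ref{reflect}) follows.

\medskip\noindent\emph{4. Summing the reflections.}
By (\ref{fans}), a fan cut by the boundary of a tube has strength $O(\eta)$. So $m_0(J)\le C\mu(\Phi^{-1}J)+C\eta$. Writing $\Phi_\#\mu$ for the image of $\mu$, we get
\begin{equation}\label{m0}
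\cN_{C\Lambda}(m_0)+\cN_\Lambda(\Phi_\#\mu)\le CN+o(1).
\end{equation}
The measure $q$ has three parts.
\begin{itemize}
\item Sources where a right-going front crosses another front or the interface. They are at most $C\delta m$, by (\ref{cross}) and Lemma \ref{inter}. The weight $a$ was chosen for this.
\item Sources created when two acoustic fronts of the same family merge. Their mass is at most $C\cK\le C\delta H+o(1)$.
\item Reflections at weak contacts. At each $x$, apply (\ref{reflect}) with $\rho$ recording the strengths $|\tilde a\sigma|$ of the arriving left-going fronts, and with $\omega=\tilde m$, $\lambda=\Theta$, $\beta=C\beta^*(x)$. Then sum over $x$ by (\ref{mink}), using $\sum\beta^*\le C\eps$.
\end{itemize}
Altogether,
\begin{equation}\label{q}
\cN_{C\delta}(q)\le C\delta H+o(1).
\end{equation}
A left-going front arriving at the interface carries no source born at the interface. So (\ref{reflect}) applies to $m_X$ with $\beta=C$ and $\omega=\tilde m_0+\tilde q$. For $\delta\le\Lambda$ it gives $\cN_{C\Lambda}(m_X)\le CN+C\Lambda H+o(1)$. Adding (\ref{m0}) and (\ref{q}),
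\[
\cN_{C\Lambda}(m)\le CN+C\Lambda H+o(1),
\]
and likewise for $\tilde m$. Fix $\Lambda$ with $C\Lambda\le\min(\Theta,1/2)$. Then
\begin{equation}\label{HN}
H\le CN+o(1).
\end{equation}

\medskip\noindent\emph{5. Conclusion.}
Define
\begin{align*}
\alpha&=Cq+C\eps\,(m+\tilde m+\Phi_\#\mu),\\
\alpha'&=C\delta m+C\big(\delta^2+\delta\mathbf 1_{\{\operatorname{dist}(x,X)\le2\}}\big)\,dx .
\end{align*}
By (Z1) and (\ref{fans}), the differences $z^0-\zeta(0+)$ and $z^1-\zeta(t_*)$ are bounded in absolute value by $C\eps(m+\tilde m+\Phi_\#\mu)(J)+C\eta$. Between any two times, $\zeta$ increases by at most $(q+b)(J)$ and decreases by at most $(q+m_X)(J)$. This gives the inequalities between $z^0$ and $z^1$, as well as $z^1-r\le\zeta\le z^0+r$. Now (\ref{width}) and (\ref{crude}) prove (i).

Part (ii) follows from (\ref{mass}). Part (iii) follows from (\ref{wh}), (\ref{convert}) and (\ref{m0})--(\ref{HN}).

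For (iv), an arriving left-going front $\sigma$ produces rarefactions of total strength at most $C|\sigma|$. If $R\le0$, Lemma \ref{inter}(c) improves this to $C\sigma_++C\delta|\sigma|$. Bound these quantities by sources as in Step 1, and compare the initial sources with $\iota$ by (Z1). We find that (\ref{reflect}) applies to $b$, with $\beta=C$ and a measure $\omega$ of mass at most $C(\iota(\R)+\delta^2)$ such that
\[
\omega(J)\le C\big((\iota+\delta\mu)(\tilde\Phi^{-1}J)+\tilde q(J)+\delta\tilde m(J)+\eta\big).
\]
For $\lambda\ge\delta$ we have $\tilde\cN_{C\lambda}(\omega)\le CN_\lambda(\iota)+C\delta N+o(1)$. Then (\ref{reflect}) and (\ref{convert}) give (iv).

Finally take $t_*=1$. Weak contacts do not move, and by Lemma \ref{inter} the changes in their strengths add up to at most $C\cK$. The shocks present at $t=0+$ and at $t=1$ account for entropy jumps of total size at most $C\sum_y(m(\{y\})^3+\tilde m(\{y\})^3)$. So (\ref{KH}) and (\ref{HN}) prove (\ref{E1}).
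\end{proof}

Step 4 plays the part of the geometric series in \cite[Section 3.1]{DP}. As there, the pulses reflected at one point form a copy of the incident train, and the copies are summed against the variation of the medium. Step 3 shows that $N_\lambda$ survives the nonlinear distortion of these copies.

\subsection{Analysis of Decay}\label{s:decay}

We first chain the steps together. Let $k\ge0$ be an integer, let $t\in(k,n_0]$ be regular, and put $\tau=t-k$. Given an interval $J$ at time $t$, before any resampling, take its successive preimages under the maps $\Phi$, down to an interval $I$ at time $k$. Let $A(J)$ and $A'(J)$ be the sums over the steps of $\alpha+b$ and $\alpha'$, evaluated on $J$ and these preimages. Both are measures in $J$.

Suppose that all the intervals have length at most one. By Proposition \ref{step}(i) and (Z2), each intermediate value of $z$ lies between $z(J)-A(J)-\varrho$ and $z_k(I)+A(J)+\varrho$. Here $\varrho=O(\eta_{\lceil t\rceil-1})$, with a constant depending on $T$. Summing the inequalities for $W$ gives, for some $\kappa\in[c\tau,C\tau]$,
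\begin{equation}\label{chain}
\kappa z(J)-E\le W(J)-W(I)\le\kappa z_k(I)+E,\qquad E=C(1+\tau)A(J)+A'(J)+\varrho .
\end{equation}

In the coordinate $\int dx/Z(\bar p,s_0(x))$ every path has speed $1+O(\delta)$. Therefore
\begin{equation}\label{spread}
\text{paths at distance $\ell$ at one time are within $C(\ell+\tau\delta)$ during a time $\tau$ before and after.}
\end{equation}

\begin{lemma}\label{oleinik}
For integers $1\le\tau\le n\le n_0$ and a bounded interval $I$, with $A,A'$ formed over $[n-\tau,n]$,
\[
(z_n)_+(I)\le C\big(|I|/\tau+A(I^\sharp)+A'(I^\sharp)/\tau\big)+o(1).
\]
If $\tau=n$, then also $(z_n)_+(I)\le|z_0|(I')+A(I^\sharp)+o(1)$, where $I'$ is the preimage of $I^\sharp$ at time $0$.
\end{lemma}

\begin{proof}
Let $J$ be a cell whose preimages all have length at most one. The left inequality in (\ref{chain}) gives $z(J)\le C(|J|/\tau+A(J)+A'(J)/\tau)+O(\eta_{n-1})$. There are $O(1/\eta_n)$ cells, so the errors sum to $o(1)$.

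The number of other cells is bounded independently of $\eta$, since preimages of different cells are disjoint. Every cell satisfies $z(J)\le A(J)+C\eta_n$. Indeed, its interior contributes $O(\eta_n)$ by (Z2), and its endpoint contributes at most $C\eps\tilde m(J)+C\eta_n$ by (Z1). Sum over the cells and use (Z3). The second claim follows in the same way from the first inequality of Proposition \ref{step}(i).
\end{proof}

\begin{proof}[Proof of (\ref{E2})]
Let $0<\theta\le1/3$ and $\tau=\lceil K^\theta/\delta\rceil$, which is less than $1/(2\eps)$. Let $n\le n_0$ and $|I|\le C$. By (\ref{spread}), the preimages of $I^\sharp$ over at most $\tau$ steps have length at most $CK^\theta$. They come near at most one interface, and do so during at most $CK^\theta$ steps. Proposition \ref{step}(ii) and (iv) give
\[
A(I^\sharp)\le CK^\theta\big(\tau\delta\eps+\delta^2+\max_{k<n}\iota_k(\R)\big),\qquad
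A'(I^\sharp)\le CK^\theta(\tau\delta^2+\delta).
\]
Use the first claim of Lemma \ref{oleinik} if $n\ge\tau$, and the second otherwise. In both cases,
\begin{equation}\label{pos}
(z_n)_+(I)\le C(K^{1-\theta}+K^{2\theta})\eps+CK^\theta\max_{k<n}\iota_k(\R)+o(1).
\end{equation}
The term with $\iota$ is absent if $I$ lies to the left of an interface $x_*$ and within distance $C$ of it.

Take such an $I$, at distance at least $2$ from $x_*$, and enlarge it by at most $1$ on each side so that its endpoints are calm. Summation by parts gives $z_n(I)=O(\eps)$. Since $|z_n|=2(z_n)_+-z_n$, the choice $\theta=1/3$ yields $|z_n|(I)\le CK^{2/3}\eps+o(1)$.

This bound extends to $I=(x_*-1,x_*)$. After a bounded number of backward steps, the preimage of $I^\sharp$ is at distance at least $2$ from $x_*$, or time $0$ is reached. Along the way, Proposition \ref{step}(i) bounds the change of $z$ on each cell from both sides, at a total cost $C\delta^2+o(1)$. The same holds for the other family, so
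\[
\iota_n(\R)+\tilde\iota_n(\R)\le CK^{2/3}\eps+o(1).
\]

Now take $\theta=1/6$ in (\ref{pos}). For every $I$ of length at most $3$, both $(z_n)_+(I)$ and $(\tilde z_n)_+(I)$ are at most $CK^{5/6}\eps+o(1)$. Choose $I\supset B$ with calm endpoints. Then $z_n/a+\tilde z_n/\tilde a=Du^n$ has mass $O(\eps)$ on $I$. The negative parts therefore obey the same bound, and (Z1) gives (\ref{E2}).
\end{proof}

\subsection{Analysis of Dissipation}\label{s:diss}

For a sequence of positive measures $\omega_n$, write
\[
\nn{\omega}_{\lambda,B}=\Big(\sum_{n<n_0}N_\lambda(\omega_n|_B)^3\Big)^{1/3},
\]
omitting $B$ when it is $\R$. Thus $\bN=\sup_{|B|=1}\nn{\mu}_{\Lambda,B}$, which is finite. Constants $C_L$ may depend on an integer $L\ge1$, while $C$ does not.

\begin{lemma}\label{diss}
For each $L$ there is $\lambda_L>0$ such that, if $\delta\le\lambda\le\lambda_L$, every unit interval $B$ satisfies
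\begin{equation}\label{d1}
\nn{|z|}_{C/L,B}\le C_L\big(\lambda\bN+\nn{\iota}_\lambda+\eps^{2/3}\big)+o(1).
\end{equation}
Here $\iota$ belongs to the interface within distance $4L+4$ of $B$, and is zero if there is none. If $B=(x_*-1,x_*)$ with $x_*\in X$, then
\begin{equation}\label{d2}
\nn{z_+}_{C/L,B}\le C_L\big(\lambda\bN+\eps^{2/3}\big)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
The indices $n<L$ and $n\ge n_0-L$ contribute at most $C_L\delta\le C_L\eps^{2/3}$. Fix any other $n$. Let $B'$ be the $(4L+10)$-neighborhood of $B$, and put
\[
M_n=\sum_{|k-n|\le L}\big(\lambda N_\Lambda(\mu_k|_{B'})+N_\lambda(\iota_k)\big).
\]
The $\ell^3$ norm of $(M_n)$ is at most $C_L(\lambda\bN+\nn{\iota}_\lambda)$. Write $y_i\preceq y_i'$ if $y_i\le y_i'+h_i+o(1)$ with $\|h_i\|\le C_LM_n+o(1)$.

Consider a chain of steps within $[n-L,n+L+1]$, and disjoint intervals $J_i$ at its top whose tubes stay within distance $4L$ of $B$. By Proposition \ref{step}(iii), each preimage of $J_i$ has length at most $C_L|J_i|+h_i'$, where $\lambda\|h_i'\|\le C_LM_n+o(1)$. Inserting this in the bounds for $\alpha,\alpha',b$ in (iii) and (iv) gives
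\begin{equation}\label{AA}
(A+A')(J_i)\preceq C_L\lambda|J_i| .
\end{equation}

\emph{Rarefactions.} Let $I_i$ be disjoint intervals within distance $1$ of $B$. Then the $I_i^\sharp$ are disjoint too. For $\lambda_L$ small, Lemma \ref{oleinik} with $\tau=L$ and (\ref{AA}) give
\begin{equation}\label{rare}
(z_n)_+(I_i)\preceq C|I_i|/L .
\end{equation}
If $I_i\subset(x_*-1,x_*)$, the measures $b$ vanish on all the preimages, so $\iota$ can be left out of $M_n$. This proves (\ref{d2}).

\emph{Compressions.} Choose a regular time $t\in(n+L,n+L+1)$ at which $\sum_{\rm shocks}|\sigma|^3\le D_{n+L}$. Let $\Psi$ be the composition of the maps $\Phi$ from $n$ to $t$. By (\ref{spread}), we can cut $B$ into at most $C$ pieces such that the paths from one piece stay within distance $1$ of each other until $t$. Tubes of single points have width at most $CL\delta\le1$.

Work in one piece. Let $J_i$ be disjoint, each either the image of a point of the piece or the open interval between two such images. Put $I_i'=\Psi^{-1}J_i$. Then (\ref{chain}) applies. By (\ref{AA}) its error satisfies $E_i\preceq C_L\lambda|J_i|\le W(J_i)$ for $\lambda_L$ small. Its right inequality thus gives $-z_n(I_i')\preceq C|I_i'|/L$. Together with (\ref{rare}),
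\begin{equation}\label{sat}
|z_n|(I_i')\preceq C|I_i'|/L .
\end{equation}
If the $J_i$ are points $y_i$, then $W(J_i)=0$. The left inequality in (\ref{chain}) gives $|I_i'|\preceq CL\,|z(\{y_i\})|$, where $z$ is taken at time $t$. Hence
\begin{equation}\label{tree}
|z_n|(\Psi^{-1}\{y_i\})\preceq C|z(\{y_i\})|,\qquad \sum_y|z(\{y\})|^3\le CD_{n+L}+o(1).
\end{equation}

Now take arbitrary disjoint intervals $I_i$ in the piece, and apply Lemma \ref{cover} to the restriction of $|z_n|$. Use (\ref{sat}) for the open intervals and (\ref{tree}) for the fibers. Summing over the pieces,
\[
N_{C/L}\big(|z_n|\,|_B\big)\le C_LM_n+CD_{n+L}^{1/3}+o(1).
\]
Take the $\ell^3$ norm in $n$ and use (\ref{energy}) to obtain (\ref{d1}).
\end{proof}

\begin{proof}[Proof of (\ref{E3})]
We apply Lemma \ref{diss} at three lengths $L_1<L_2<L_3$, and omit the terms $o(1)$. Consider an interface. By symmetry assume $R\le0$. By (\ref{iota}), $\iota$ involves only the positive part of $\tilde z$ on its incoming side. So (\ref{d2}) for the left-going family, with $\lambda=\delta$, gives
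\[
\nn{\iota}_{C/L_3}\le C_{L_3}\big(\delta\bN+\eps^{2/3}\big).
\]
The measure $\tilde\iota$ is at most $|z|$ on $(x_*-1,x_*)$. So (\ref{d1}), with $\lambda=C/L_3$, gives
\[
\nn{\tilde\iota}_{C/L_2}\le C_{L_2}\big(\bN/L_3+\nn{\iota}_{C/L_3}+\eps^{2/3}\big).
\]
Both measures are now controlled at every interface. Apply (\ref{d1}) once more, to both families and any $B$, with $L=L_1$ and $\lambda=C/L_2$. Choose $L_1$ so large that $C/L_1\le\Lambda$. By (Z1) and (\ref{mink}),
\[
\bN\le C_{L_1}\Big(\frac1{L_2}+\frac{C_{L_2}}{L_3}+C_{L_2}C_{L_3}\delta\Big)\bN
+C_{L_1}C_{L_2}C_{L_3}\,\eps^{2/3}+o(1).
\]
Choose $L_2$, then $L_3$, then $\eps_0$, so that the three conditions $\delta\le\lambda\le\lambda_L$ hold and the coefficient of $\bN$ is at most $1/2$. The lengths depend only on $\bar p$, $\mathcal S$ and the equation of state. This proves (\ref{E3}), and completes the proof of Theorem \ref{main}.
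\end{proof}

\section{Discussion}

The result leaves several questions open.
\begin{itemize}
\item \emph{Infinite energy.} Hypothesis (\ref{hyp2}) enters through (\ref{energy}), which supplies the calm points and bounds the dissipation. We do not know whether the $L^2$ condition can be dropped from Corollary \ref{cor}. Doing so would allow different pressures at $\pm\infty$.
\item \emph{Total variation.} Our bounds are local. When the data have finite total variation, we do not determine how fast the variation on the whole line can grow.
\item \emph{Large sound waves.} The proof needs weak shocks, whose mergers produce cubic reflections. Global $BV$ bounds for arbitrary large oscillations of pressure and velocity are not addressed here.
\end{itemize}

\appendix
\section{Additional proofs}

\noindent{\bf Proof of Lemma \ref{inter}.}
The wave curves are $C^2$ with Lipschitz second derivatives \cite[Chapter 5]{B}. So are the outgoing strengths, as functions of the incoming ones. The changes in (a) and (b) vanish when either incoming strength does, so they are bounded by the product.

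In (a) they also vanish when both waves are rarefactions. The flow is then isentropic, and each wave changes just one of the invariants $u\pm\int dp/Z$, by twice its strength. The mixed second derivative is therefore zero at the origin, which gives the cubic bound.

The entropy jump across an acoustic wave is $\min(\sigma,0)^3$ times a smooth function of $\sigma$ and the left state. When $\sigma$ crosses a weak wave $\sigma'$ of another family, its left state changes by $O(|\sigma'|)$ and its strength by $O(|\sigma\sigma'|)$. Its entropy jump thus changes by $O(|\sigma|^3|\sigma'|)$. A wave reflected at a contact carries an entropy jump $O(|\sigma\sigma'|^3)$. The contact makes up the difference, which gives the remaining bounds in (a) and (b).

In (c), matching $u$ and $p$ across the interface shows that the reflected and transmitted strengths satisfy $\sigma'+\sigma''=\sigma$ and $-Z_-\sigma'+Z_+\sigma''=Z_-\sigma+O(\delta|\sigma|)$. Solving gives the claim. \qed

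\bigskip
\noindent{\bf Proof of Lemma \ref{ft}.}
We follow \cite[Chapter 7]{B}, with the customary extra weight on waves approaching a strong discontinuity. Let $V$ be the total strength of the fronts other than the interface, with weight $5$ for acoustic fronts moving toward it. Let $Q$ be Glimm's sum of $|\sigma\sigma'|$ over approaching pairs of these fronts. Initially $V\le C\delta$ and $Q\le C\delta^2$.

While $V$ is small, a node off the interface has $\Delta V\le C|\sigma\sigma'|$ and $\Delta Q\le-|\sigma\sigma'|/2$. An acoustic hit on the interface has $\Delta V\le-|\sigma|$ and $\Delta Q\le4|\sigma|V$, by Lemma \ref{inter}(c). It changes the entropy jump there by $O(|\sigma|^3)$. So $V+C'Q$ decreases for a large constant $C'$. This gives $V\le C\delta$ and the bound on the sum over hits. The balance for $Q$ then gives the bound on the sum over nodes. It follows that $\sum\beta^*\le C\eps+C\delta^2\le C\eps$. The pointwise bounds follow by adding up the jumps from $x=-\infty$.

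At most $C/\rho_0$ nodes off the interface use the Riemann solution. Only these create new physical fronts moving toward the interface. Hence there are finitely many hits, fronts and nodes. A rarefaction or non-physical front grows by a factor at most $1+C|\sigma'|$ on crossing a weak front $\sigma'$. It meets total weak strength at most $C\delta$, and it crosses the interface at most once. So it never exceeds $C$ times its strength at birth, and it suffices to cut fans into pieces of size $c\eta$.

It remains to bound the non-physical fronts. Give the initial fronts generation $1$. A front that continues incoming ones of its family inherits their least generation. A front reflected at the interface inherits that of the incident front. Any other new front gets the largest incoming generation plus one. The number of fronts of generation less than $k$ is bounded independently of $\rho_0$.

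Let $V_k$ and $Q_k$ be the parts of $V$ and $Q$ that involve a front of generation at least $k\ge2$. Let $S_k$ be the sum of $|\sigma\sigma'|$ over the nodes off the interface that involve such a front. The quantity $V_k+C'Q_k$ starts at zero, and changes as follows.
\begin{itemize}
\item It decreases by at least $|\sigma\sigma'|$ at the nodes counted in $S_k$, and it decreases at hits of generation at least $k$.
\item It increases by at most $C|\sigma\sigma'|$ at nodes off the interface whose largest generation is $k-1$.
\item It increases by at most $C\delta\sup_tV_k$ in total at all other nodes.
\end{itemize}
Hence $\sup_tV_k+S_k\le C(S_{k-1}-S_k)$. Both $S_k$ and $\sup_tV_k$ therefore decay geometrically, uniformly in $\rho_0$. Choose $k$ with $\sup_tV_k\le\eta/2$. Each non-physical front has strength at most $C\rho_0$, so those of lower generation total at most $\eta/2$ when $\rho_0$ is small. \qed

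\end{document}
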